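\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\newcommand{\J}{\mathbb J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\im}{im}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Curvature nullity of K\"ahler manifolds]
{Curvature nullity and the global geometry\\ of K\"ahler manifolds}
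\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A K\"ahler metric has nullity if, at every point, its curvature agrees with
that of a complex space form on some nonzero tangent vector. This is the
curvature condition which governs c-projective mobility at least three. We
classify the closed manifolds satisfying it when the space form is not flat,
without assuming that a c-projectively equivalent metric exists. For positive
curvature and real-analytic metrics, they are the complex projective spaces,
the twistor spaces of positive quaternion-K\"ahler manifolds, and the
homogeneous flag manifolds $P(T^*\C P^{n+1})$. For negative curvature it is
enough that the metric be smooth, complete and of finite volume: the universal
cover is then a complex hyperbolic space, a Siegel--Jacobi space, or
$P(T^*\C H^{n+1})$. An appendix shows that in the flat case the nullity of a
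closed analytic manifold comes from an abelian group of isometries of the
universal cover.
\end{abstract}

\maketitle

\section*{Introduction}

This article concerns a curvature condition which has entered K\"ahler
geometry twice, for unrelated reasons. Let $R$ be the curvature of a K\"ahler
manifold $(M,g,J,\omega)$ of real dimension $2m\geq4$, and let $K$ be the
algebraic curvature tensor of constant holomorphic sectional curvature (CHSC)
equal to $1$.

\begin{defn}
The metric $g$ \emph{has nullity} if for every $p\in M$ there are a number
$B\in\R$ and a nonzero $Z\in T_pM$ such that $\cN=R+4BK$ satisfies
$\cN(X,Y)Z=0$ for all $X,Y\in T_pM$.
\end{defn}

The first appearance was in the theory of isometric immersions. Chern and
Kuiper~\cite{CK} introduced the case $B=0$ and Gray~\cite{Gray} the general
one. The null vectors are tangent to a totally geodesic foliation whose generic
leaves are complete when $g$ is~\cite{Maltz}, and the Riccati equation along
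these leaves restricts their dimension~\cite{Abe,Ferus}. Riemannian
classification results have needed further hypotheses, such as leaves of small
codimension~\cite{FZ,GG} or homogeneity~\cite{DOV}.

The second appearance was in c-projective geometry. The \emph{mobility}
$D(g,J)$ is the dimension of the space of hamiltonian $2$-forms~\cite{ACG}, or
equivalently of the space of K\"ahler metrics c-projectively equivalent to $g$.
Building on~\cite{FKMR}, Calderbank, Matveev and Rosemann~\cite{CMR} proved
that a metric with $D(g,J)\geq3$ and a nonparallel hamiltonian $2$-form has
nullity; see also~\cite{CEMN}. They described locally all metrics having both
nullity and a nonparallel hamiltonian $2$-form. These involve arbitrary
K\"ahler metrics of lower dimension, but the only closed manifold among them is
$\C P^m$ \cite[Theorems 3 and 4]{CMR}. Their arguments rest on the $2$-form,
and leave open what the curvature condition means by itself.

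\smallbreak
We answer this question for $B\neq0$, in all dimensions and with no assumption
on the dimension of the null spaces. The number $B$ is constant
(Lemma~\ref{lem:schur}), and the answer depends on its sign.
\begin{itemize}
\item If $B<0$ and $M$ is closed and real-analytic, then $M$ is $\C P^m$, or
the twistor space of a positive quaternion-K\"ahler manifold with its canonical
K\"ahler--Einstein metric, or $P(T^*\C P^{n+1})$ with any homogeneous K\"ahler
metric (Theorem~\ref{thm:pos}).
\item If $B>0$ and $M$ is complete of finite volume, then its universal cover
is $\C H^m$, or the Siegel--Jacobi space, or $P(T^*\C H^{n+1})$, each with a
homogeneous metric (Theorem~\ref{thm:neg}). The second of these covers
universal elliptic curves and the Kuga families of abelian surfaces over
Shimura curves.
\end{itemize}
All of these spaces do have nullity. In particular, twistor spaces are
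characterized, together with $\C P^m$, by a pointwise condition on the
curvature of a positive K\"ahler--Einstein metric. No contact structure,
fibration or real structure is assumed (Corollary~\ref{cor:KE}).

For $B=0$ there can be no such list, as the product of a flat torus with any
K\"ahler manifold has nullity. The appendix proves a structure theorem instead.
It suffices to classify the closed simply connected analytic K\"ahler manifolds
with nullity, for all $B$ (Corollary~\ref{cor:sc}). We do not know whether
analyticity can be dropped when $B\leq0$; it is automatic for
K\"ahler--Einstein and extremal metrics.

\smallbreak
Two earlier classifications resemble ours. Nagy~\cite{Nagy} obtained twistor
spaces from totally geodesic complex foliations which are \emph{riemannian}. A
nullity foliation is not assumed to have this property, and most of
Section~\ref{sec:pos} goes into deriving it. Jahnke and Radloff~\cite{JR} found
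Kuga families alongside the space forms when classifying projective manifolds
with holomorphic projective structures.

Section~\ref{sec:basics} uses the complex cone of~\cite{CMR,MR} to move the
problem to the space of leaves, and presents the examples. In
Section~\ref{sec:pos} the leaves are rational curves, and we use the twistor
methods of Kodaira, Penrose and Ward~\cite{HKLR,Kodaira,Ward}. The main step,
Proposition~\ref{prop:centre}, shows that the curvature is a cubic form whose
centre, in the sense of Harrison~\cite{Harrison}, is trivial. This produces a
real structure, and the proof then ends with an argument modelled on those of
Hitchin~\cite{Hitchin} and LeBrun--Salamon~\cite{LS}. In Section~\ref{sec:neg}
the leaves are hyperbolic, and we use the recurrence of their geodesic flow, in
the spirit of the finite volume arguments of~\cite{FZ,GG}.

\section{Curvature nullity and the complex cone}\label{sec:basics}

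\subsection{The nullity foliation}

Throughout, $M$ is connected and $g$ is a smooth positive definite K\"ahler
metric with nullity. We write $\Delta_p\subset T_pM$ for the kernel of $\cN$ at
$p$; it is a complex subspace. The following Schur lemma is proved
in~\cite{CMR} in the presence of a nonparallel hamiltonian $2$-form; see
also~\cite{CEMN}.

\begin{lem}\label{lem:schur}
The number $B$ is unique and independent of $p$.
\end{lem}
\begin{proof}
Take unit null vectors $Z$ at $p$ and $Z'$ at a nearby point $p'$, and identify
the tangent spaces by parallel transport. The bisectional curvature of $Z,Z'$
is $-4B(p)\kappa$ at $p$ and $-4B(p')\kappa$ at $p'$, where $\kappa\geq\frac12$
is their bisectional curvature for $K$. So $B$ is unique and locally Lipschitz.

Almost every $p$ is both a point of differentiability of $B$ and a density
point of the set where $\dim\Delta=\dim\Delta_p$. Along this set $\Delta$ is
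continuous. Given $0\neq Z\in\Delta_p$, we may therefore approach $p$ from any
direction $X$ with null vectors $Z'\to Z$. As $\cN(\cdot,\cdot,Z',JZ)$ vanishes
at both $p'$ and $p$, we get $(\nabla_X\cN)(\cdot,\cdot,Z,JZ)=0$. The second
Bianchi identity gives $\d B\wedge K(\cdot,\cdot,Z,JZ)=0$. This $2$-form
$K(\cdot,\cdot,Z,JZ)$ is nondegenerate and $m\geq2$, so $\d B=0$ at $p$.
\end{proof}

Let $k\geq1$ be the minimum of $\dim_\C\Delta_p$, let $U$ be the open set where
it is attained, and put $q=m-k$. If $q=0$ then $g$ has CHSC, so we assume
$q>0$. On $U$, the distribution $\Delta$ is integrable, with totally geodesic
leaves of CHSC $-4B$ \cite{Gray}. Until the appendix we suppose $B\neq0$, and
rescale so that $B=\pm1$.

\subsection{The cone and the space of leaves}\label{subsec:cone}

Locally, let $\cL$ be a hermitian holomorphic line bundle with curvature form
$-2B\omega$. The \emph{cone} $\hat M$ is $\cL^{-1}$ without its zero section,
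with K\"ahler form $-\frac i2B\,\partial\bar\partial r^2$, where $r$ is the
norm. It is positive definite if $B=-1$ and has one negative complex direction
if $B=1$. Its Euler field $\cC$ satisfies $\hat\nabla\cC=\Id$, and its
curvature is the horizontal lift of $\cN$; see~\cite{MR}
and~\cite[Appendix A]{CMR}.

The vector fields parallel along the fibres of $\hat M\to M$ are those
homogeneous of degree $-1$. Thus $T\hat M$ descends to a hermitian holomorphic
bundle $V$ on $M$, with
\begin{equation}\label{eq:V}
0\to\cL^{-1}\to V\to TM\otimes\cL^{-1}\to0 .
\end{equation}
As a holomorphic bundle, $V=(J^1\cL)^*$ depends only on the holomorphic
structure of $\cL$. Its hermitian metric $h$ determines $g$
through~\eqref{eq:V}, and has Chern curvature $\cN$.

Let $Y$ be a local space of leaves of $\Delta$ in $U$; it has real dimension
$2q$. Since $\cN(\Delta,\cdot)=0$, the bundle $V$, with its metric and
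connection, is pulled back from $Y$. Over $Y$ it splits orthogonally as
$V=E\oplus H$, where $E$ has rank $k+1$ and is the kernel of the curvature,
and $H$ is positive definite of rank $q$. We write the connection and its
curvature as
\[
\begin{bmatrix}\nabla^E&-\theta^*\\ \theta&\nabla^H\end{bmatrix},\qquad
\begin{bmatrix}0&0\\0&\Omega\end{bmatrix},
\]
where $\theta$ is a $1$-form on $Y$ with values in $\Hom(E,H)$. Computing the
curvature, and applying the Bianchi identity, gives
\begin{gather}
\d^\nabla\theta=0,\qquad F^E=\theta^*\wedge\theta,\qquad
F^H=\Omega+\theta\wedge\theta^*,\label{eq:structure}\\
\Omega\wedge\theta=0,\qquad \d^\nabla\Omega=0.\label{eq:bianchi}
\end{gather}

The Euler field takes values in $E$. As $\hat\nabla\cC=\Id$, it identifies
$\hat M$ locally with an open subset of the total space of $E$, and $M$ with an
open subset of $P(E)$. If $x$ is the tautological section, the components of
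$\nabla^Ex+\theta x$ are a basis of $(1,0)$-forms on $\hat M$. In particular,
for $x\in\hat M$ over $y\in Y$, the map
\[
\theta_x\colon T_yY\to H_y,\qquad u\mapsto\theta(u)x
\]
is a real linear isomorphism, and the curvature of the cone at $x$ is
$\Omega(\theta_x^{-1}\cdot,\theta_x^{-1}\cdot)$. Hence $\Omega$ is
\emph{nondegenerate}: it has no kernel as a $2$-form, and its values have no
common kernel in $H$. Finally, the Ricci form of $g$ is
\begin{equation}\label{eq:ricci}
\Ric(\omega)=-2(m+1)B\,\omega+\rho,\qquad\rho=i\tr\Omega ,
\end{equation}
and $\rho$ is pulled back from $Y$.

The next lemma is classical~\cite{Maltz}, and quickly proved in this language.

\begin{lem}\label{lem:complete}
If $g$ is complete, so are the leaves of $\Delta$ in $U$.
\end{lem}
\begin{proof}
A geodesic $[0,1)\to U$ in a leaf lifts to a curve $x(t)$ in a fixed space
$E_y$, and both extend to $t=1$. If $\theta_{x(1)}u=0$ then $\Omega(u,\cdot)=0$,
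because the curvature is bounded along the geodesic; so $u=0$. Thus
$\theta_{x(1)}$ is invertible, $\cN$ has the same rank at the endpoint as
before it, and the endpoint lies in $U$.
\end{proof}

We extend forms on $Y$ complex linearly to $T^\C Y$. The $(0,1)$-vectors of the
complex structure defined on $T_yY$ by $\theta_x$ form the subspace
\[
\Pi_x=\{u\in T^\C_yY:\theta(u)x=0\}.
\]
Thus $T^\C_yY=\Pi_x\oplus\overline\Pi_x$. The curvature of the cone has type
$(1,1)$, so $\Omega$ vanishes on $\Pi_x$ and on $\overline\Pi_x$.

\begin{lem}\label{lem:scalar}
If $\theta$ maps $T^\C Y$ onto $\Hom(E,H)$, then every parallel endomorphism of
$V$ is a multiple of the identity.
\end{lem}
\begin{proof}
It commutes with $\Omega$, and so preserves $E$ and $H$. It then commutes with
$\theta$, hence with all of $\Hom(E,H)$.
\end{proof}

\subsection{Examples}\label{subsec:examples}

Let $M$ be the twistor space of a quaternion-K\"ahler $4n$-manifold of positive
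scalar curvature, with its canonical K\"ahler--Einstein metric~\cite{Salamon}.
(For $n=1$, quaternion-K\"ahler means self-dual and Einstein.) Its cone is
hyperk\"ahler~\cite{Swann}. The curvature of the cone annihilates $\cC$ and
commutes with the quaternions, so it annihilates the quaternionic span of
$\cC$. Hence the twistor fibres lie in the nullity, with $B<0$.

The other examples come from the following observation.

\begin{lem}\label{lem:weights}
Let $SU(2)$ or $SU(1,1)$ act on $M$ by holomorphic isometries. Suppose that the
diagonal circle fixes $p$, acts with weight $2$ on a complex line in $T_pM$
which is the tangent space of the orbit, and acts with weight $1$ on its
orthogonal complement. Then this line lies in the nullity at $p$, with $B<0$ or
$B>0$ respectively.
\end{lem}
\begin{proof}
Let $\xi,\xi'$ be the Killing fields, orthogonal to the circle in the Lie
algebra, with values $T,JT$ at $p$. The weights on $\End_\C T_pM$ are $0,\pm1$,
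so $\nabla\xi=\nabla\xi'=0$ at $p$. The orbit is therefore a totally geodesic
sphere or hyperbolic plane, and $R(T,JT)=\pm\nabla[\xi,\xi']$ is a multiple of
the generator of the circle. So is $K(T,JT)$, whence $\cN(T,JT)=0$ for a number
$B$ of the stated sign. By the weights, a complex component
$\cN(T,\bar X,Z,\bar Z')$ vanishes if $X$ and $Z'$ are both orthogonal to the
line. The remaining components are those of $\cN(T,JT)$.
\end{proof}

Write $\C^{n+2}=L_0\oplus\C^n\oplus L_1$. At the flag
$L_0\subset L_0\oplus\C^n$, the manifold of pairs (line $\subset$ hyperplane)
has tangent space
\[
\Hom(L_0,\C^n)\oplus\Hom(\C^n,L_1)\oplus\Hom(L_0,L_1),
\]
on which the diagonal circle of $SL(L_0\oplus L_1)$ has weights $1,1,2$.
Lemma~\ref{lem:weights} applies to the following homogeneous spaces.
\begin{enumerate}
\item The flag manifold $\F^{2n+1}=P(T^*\C P^{n+1})$, under $SU(n+2)$.
Combining the Fubini--Study forms of its two projections gives the invariant
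K\"ahler metrics. They have coefficients $(a,b,a+b)$ on the three summands,
with $a,b>0$, and they represent every K\"ahler class.
\item Its open subset $\D^{2n+1}=P(T^*\C H^{n+1})$, where the line is negative
for a form of signature $(n+1,1)$, under $SU(n+1,1)$. The same construction
gives K\"ahler metrics $g_{a,b}$ with coefficients $(a,b,a-b)$, for $a>b>0$.
\item The Siegel--Jacobi space
$\J^m=\{(\tau,z)\in\C\times\C^{m-1}:\operatorname{Im}\tau>0\}$, with K\"ahler
potential
$-\log\operatorname{Im}\tau+|\operatorname{Im}z|^2/\operatorname{Im}\tau$. Its
metric is invariant under $O(m-1)$, under $z\mapsto z+u\tau+v$ for
$u,v\in\R^{m-1}$, and under $SL_2(\R)$ acting by
$(\tau,z)\mapsto\bigl(\frac{a\tau+b}{c\tau+d},\frac z{c\tau+d}\bigr)$.
\end{enumerate}
Torsion-free cocompact lattices in $SU(n+1,1)$ give closed quotients of
$\D^{2n+1}$. Fibre powers of universal elliptic curves are finite volume
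quotients of $\J^m$, and Kuga families over compact Shimura curves are closed
quotients of $\J^3$.

\section{Rational leaves and twistor spaces}\label{sec:pos}

\begin{thm}\label{thm:pos}
A closed connected real-analytic K\"ahler manifold of real dimension $2m\geq4$
has nullity with $B<0$ if and only if it is holomorphically isometric, up to
scale, to one of the following\textup:
\begin{enumerate}
\item $\C P^m$ with the Fubini--Study metric\textup;
\item the twistor space of a closed quaternion-K\"ahler manifold of positive
scalar curvature, with its canonical K\"ahler--Einstein metric\textup;
\item the flag manifold $\F^m$ with a homogeneous K\"ahler metric.
\end{enumerate}
\end{thm}

We have seen that these manifolds have nullity. For the converse, let $B=-1$
and $q>0$.

\subsection{The curvature as a cubic form}\label{subsec:cubic}

This subsection only needs $g$ to be smooth and complete. By
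Lemma~\ref{lem:complete}, each leaf in $U$ is a $\C P^k$. By Reeb stability it
has a neighbourhood $Y\times\C P^k$, with $Y$ a ball. The bundle $\cL$ exists
on this neighbourhood, which is all of $P(E)$.

\begin{lem}\label{lem:segre}
We have $k=1$, and $q=2n$ is even. The subspaces $\Pi_x$, $0\neq x\in E_y$,
span $T_y^\C Y$, and $\theta\colon T^\C Y\to E^*\otimes H$ is an isomorphism.
\end{lem}
\begin{proof}
As in Ferus' estimate~\cite{Ferus}, the first assertion is topological. The
maps $\theta_x$ trivialize the real bundle underlying $\cO(1)\otimes H_y$ over
$P(E_y)=\C P^k$. The vanishing of its classes $p_1$ and $w_2$ forces $k=1$ and
$q$ even. Now consider the exact sequence of holomorphic bundles
\[
0\to\Pi\to T_y^\C Y\otimes\cO\to\cO(1)\otimes H_y\to0 .
\]
A linear form vanishing on every $\Pi_x$ is a section of
$\cO(-1)\otimes H_y^*$, hence zero. So the $\Pi_x$ span. If $\theta(u)=0$, then
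$u$ lies in every $\Pi_x$, so $\Omega(u,\Pi_x)=0$ for all $x$ and $u=0$. Thus
$\theta$ is injective, and the dimensions agree.
\end{proof}

We identify $T^\C Y=E^*\otimes H$. The connection $\nabla$ induced by
$\nabla^E$ and $\nabla^H$ is torsion-free, since $\d^\nabla\theta=0$. It need
not commute with complex conjugation. The subspaces $\Pi_x$ are those of the
form $\alpha\otimes H$, and $\Omega$ vanishes on them. Hence
\[
\Omega(\alpha\otimes a,\beta\otimes b)\,c=(\alpha\wedge\beta)\,W(a,b,c)
\]
for a tensor $W$, symmetric in $a,b$, with values in $H\otimes\Lambda^2E$. We
suppress the line bundle $\Lambda^2E$ from now on. For a local section $\alpha$
of $E^*$ we abbreviate $\nabla_{\alpha\otimes v}$ to $\nabla_v$.
Evaluating~\eqref{eq:bianchi} on two vectors in $\alpha\otimes H$ and one in
$\beta\otimes H$ shows that
\begin{equation}\label{eq:symmetric}
W(a,b,c)\quad\text{and}\quad(\nabla_vW)(a,b,c)\quad
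\text{are symmetric in all their arguments.}
\end{equation}
By nondegeneracy, $W$ has no kernel and its values span $H$.

We need two facts of the kind familiar from the Ward correspondence.

\begin{lem}\label{lem:ward}
Let $\ell=P(E_y)$ be a leaf in $U$.
\begin{enumerate}
\item Let $\omega'=\omega+i\partial\bar\partial\psi$ be a K\"ahler form near
$\ell$ whose nullity, also with $B=-1$, contains $\Delta$. Then
$\omega'=\omega$ near $\ell$.
\item There is an infinitesimal neighbourhood of $\ell$ on which $V$ is not
holomorphically trivial.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The two K\"ahler forms give hermitian metrics $h,h'$ on the same
holomorphic bundle $V$. Both curvatures annihilate $T\ell$, so the difference
of the Chern connections restricts to a holomorphic section of
$(T^*M\otimes\End V)|_\ell$. But $V|_\ell$ is trivial and
$T^*M|_\ell=\cO(-2)\oplus\cO(-1)^q$, so the difference vanishes. The same holds
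on nearby leaves. Thus $h^{-1}h'$ is parallel, and it is scalar by
Lemma~\ref{lem:scalar}.

(2) Otherwise, patching local frames gives a smooth frame $s$ near $\ell$ with
$\bar\partial s=O(d^4)$, where $d$ is the distance to $\ell$. The bundle $V$ is
flat along the leaves, and on $\C P^1$ the operator $\bar\partial$ is
invertible modulo constants. So $s$ differs by $O(d^4)$ from its average over
the leaves. This average is a frame $s_0$ pulled back from $Y$, with
$\bar\partial s_0=O(d^3)$. Its connection matrix is a $1$-form on $Y$ whose
restriction to every $\Pi_x$ is $O(d^3)$. As the $\Pi_x$ span, the whole
connection matrix is $O(d^3)$. So $\Omega_y=0$, a contradiction.
\end{proof}

\subsection{The centre of the curvature}

The \emph{centre} of $W$ at a point of $Y$ is
\[
\cZ=\{P\in\End H:W(Pa,b,c)=W(a,Pb,c)\text{ for all }a,b,c\}.
\]
Its elements can be moved freely among the three arguments of $W$. Since $W$
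has no kernel, it follows that $\cZ$ is a commutative algebra.

The algebra $\Id\otimes\cZ$ consists of all endomorphisms of $T^\C Y$ which are
self-adjoint for $\Omega$. Indeed, a component in
$\mathfrak{sl}(E^*)\otimes\End H$ of such an endomorphism gives $P$ with
$W(Pa,b,c)$ skew in $a,b$ and symmetric in $b,c$, so $P=0$. Hence complex
conjugation on $T^\C Y$ induces a conjugation $P\mapsto\bar P$ of $\cZ$.

If $P=\bar P$, then $P$ is self-adjoint in the first two arguments of the
algebraic curvature tensor
$\operatorname{Re}h(\Omega(\cdot,\cdot)\theta_x\cdot,\theta_x\cdot)$ on $T_yY$.
By pair symmetry it is self-adjoint in the last two, that is,
$\Omega(u,v)P=P^*\Omega(u,v)$. Extending complex linearly, we obtain
\begin{equation}\label{eq:dagger}
W(Pa,b,c)=P^\dagger W(a,b,c),\qquad P^\dagger:=(\bar P)^*,
\end{equation}
for all $P\in\cZ$.

\begin{lem}\label{lem:derivation}
On an open set where $\cZ$ has constant dimension, let $\alpha,v,Q$ be sections
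of $E^*,H,\cZ$. Then
\[
\delta(P)=\nabla_{Qv}P-Q\,\nabla_vP
\]
is a derivation of the algebra of sections of $\cZ$.
\end{lem}
\begin{proof}
The Leibniz rule holds because $Q$ commutes with $\cZ$. We must show that
$\delta(P)\in\cZ$. Differentiating~\eqref{eq:dagger} gives
\begin{align*}
\lambda_a(v,b,c)&:=W((\nabla_vP)a,b,c)-(\nabla_vP^\dagger)W(a,b,c)\\
&\phantom:=P^\dagger(\nabla_vW)(a,b,c)-(\nabla_vW)(Pa,b,c).
\end{align*}
By the first line, $\lambda_a(v,Qb,c)=\lambda_a(v,b,Qc)$. By the second line
and~\eqref{eq:symmetric}, $\lambda_a$ is symmetric. So
$\lambda_a(Qv,b,c)=\lambda_a(v,b,Qc)$, which by the first line reads
\[
W(\delta(P)a,b,c)=(\nabla_{Qv}P^\dagger)W(a,b,c)-(\nabla_vP^\dagger)W(a,b,Qc).
\]
The right hand side is symmetric in $a,b,c$, as required.
\end{proof}

\begin{prop}\label{prop:centre}
If $g$ is complete and real-analytic, then $\cZ=\C\,\Id$ on a dense open subset
of $Y$.
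\end{prop}
\begin{proof}
We work on the dense open set where $\cZ$, the powers of its nilradical $\fn$,
and their images in $H$ have locally constant dimension.

\smallbreak\emph{First step: $\fn=0$.} Suppose that
$\fn^r\neq0=\fn^{r+1}$ with $r\geq1$, and put $I=\fn^rH$. Then $W(I,I,\cdot)=0$,
and $E^*\otimes I$ is invariant under conjugation.

If $P^j=0$, then $0=\delta^j(P^j)\equiv j!\,\delta(P)^j$ modulo $P$, so
$\delta(P)$ is nilpotent. Hence the derivations of Lemma~\ref{lem:derivation}
preserve $\fn$ and $\fn^r$. For sections $P,Q$ of $\fn^r$ and $v,b$ of $H$, it
follows that
\[
\nabla_{Qv}(Pb)=\delta(P)b+Q(\nabla_vP)b+P\nabla_{Qv}b\in I .
\]
So $I$ is parallel in $H$ along $E^*\otimes I$, and $E\oplus I$ is parallel in
$V$ along $E^*\otimes I$. This says that $E\oplus I$ is a totally geodesic
complex distribution on the cone. It projects to a totally geodesic complex
foliation of an open subset of $M$. The leaves of this foliation contain those
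of $\Delta$, they have complex dimension $j\geq2$, and the
$\End TM$-valued $2$-form $\cN$ pulls back to zero on them. In particular they
have CHSC $4$.

By completeness and analyticity, a germ of such a leaf continues to a totally
geodesic holomorphic isometric immersion $f\colon\C P^j\to M$ with $f^*\cN=0$.
It maps a line onto a leaf $\ell$ of $\Delta$ in $U$. Pulling back to a normal
disc bundle, we may treat $f$ as an embedding, with $\cL$ and $V$ defined
around it. As $f^*\cN=0$, the bundle $V$ is flat, hence trivial, on $\C P^j$,
and the normal bundle is $\nu=\cO(1)^{m-j}$. The obstructions to extending a
frame of $V$ to the successive infinitesimal neighbourhoods of $\C P^j$ lie in
the groups $H^1(\C P^j,S^i\nu^*\otimes V)$. These vanish because $j\geq2$. So
$V$ is trivial on all infinitesimal neighbourhoods of $\C P^j$, and therefore
on those of $\ell$. This contradicts Lemma~\ref{lem:ward}(2).

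\smallbreak\emph{Second step: there are no idempotents.} If
$\cZ\neq\C\,\Id$, it now has a local section $P\neq0,\Id$ with $P^2=P$. Put
$H_1=\im P$, $H_2=\ker P$ and $T_i=E^*\otimes H_i$. Derivations of a
commutative algebra annihilate idempotents, so Lemma~\ref{lem:derivation} with
$Q=P$ gives $(\Id-P)\nabla_vP=0$ for $v\in H_1$. Thus $H_1$ is parallel along
$T_1$, and likewise $H_2$ along $T_2$. Since $\nabla$ is torsion-free, $T_i$ is
involutive, and $F^H(T_i,T_i)$ preserves $H_i$.

The endomorphisms $(\theta\wedge\theta^*)(T_i,T_i)$ have image in $H_i$,
so~\eqref{eq:structure} gives $W(H_i,H_i,H_i)\subset H_i$.
By~\eqref{eq:dagger}, this means $\im P^\dagger\subset H_1$ and
$\im(\Id-P^\dagger)\subset H_2$. Hence $P^\dagger=P$, that is, $P^*=\bar P$. So
$P$ commutes with its adjoint, and is an orthogonal projection with $P=\bar P$.
Therefore $T_1,T_2$ are real, and $H_1=H_2^\perp$ is parallel along $T_2$ as
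well as $T_1$.

It follows that all values of $F^H$ preserve $H_1$. However, for nonzero real
$u\in T_1$, $v\in T_2$, and for $a\in H_1$, we have $\Omega(u,v)=0$ and
\[
F^H(u,v)a=-\theta(v)\theta(u)^*a\in H_2 .
\]
This is nonzero for some $a$, since $\theta(u)$ and $\theta(v)$ are injective.
We have reached a contradiction.
\end{proof}

\subsection{The real structure}

From now on $M$ is closed and analytic, so $M\setminus U$ is a proper
real-analytic subset.

\begin{lem}\label{lem:sigma}
There is a fixed-point-free antiholomorphic involution $\sigma$ of $U$,
preserving each leaf, such that $\Pi_{\sigma x}=\overline\Pi_x$.
\end{lem}
\begin{proof}
Let $\alpha,\beta$ be a basis of $E^*_y$ with $\Pi_x=\alpha\otimes H$. Its
complement $\overline\Pi_x$ is a graph $\{\beta\otimes a+\alpha\otimes Pa\}$,
and the vanishing of $\Omega$ on $\overline\Pi_x$ says that $P\in\cZ$. By
Proposition~\ref{prop:centre} and continuity, $P$ is scalar. So
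$\overline\Pi_x=\Pi_{\sigma x}$ for a unique point $\sigma x\neq x$ of
$P(E_y)$. This defines a smooth involution.

By the description of $(1,0)$-forms in \S\ref{subsec:cone}, a complex tangent
vector $\xi$ of $P(E)$, lying over $u\in T^\C Y$, has type $(0,1)$ if and only
if $u\in\Pi$ and $\nabla_\xi\Pi\subset\Pi$. Conjugating, $\d\sigma(\xi)$ has
type $(1,0)$ if and only if $u\in\Pi$ and $\bar\nabla_\xi\Pi\subset\Pi$, where
$\bar\nabla$ is the conjugate connection. We must show that these conditions
agree.

Both connections are torsion-free and preserve the family of subspaces
$\alpha\otimes H$. So $S=\bar\nabla-\nabla$ is symmetric, with
$S_u\in\End E^*\otimes\Id+\Id\otimes\End H$. Modulo $\alpha\otimes H$ we have
$S_{\alpha\otimes a}(\alpha\otimes b)=s(a)\,\beta\otimes b$ for a linear form
$s$. Symmetry gives $s(a)b=s(b)a$, so $s=0$ because $q\geq2$. Thus
$S_u\Pi\subset\Pi$ for $u\in\Pi$.
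\end{proof}

The form $\omega'=-\sigma^*\omega$ is K\"ahler on $U$, with the same nullity
foliation. Since $\sigma^*\rho=\rho$, equation~\eqref{eq:ricci} gives
\begin{equation}\label{eq:fano}
\Ric(\omega)+\Ric(\omega')=2(m+1)(\omega+\omega').
\end{equation}

\begin{prop}\label{prop:extend}
The involution $\sigma$ extends to a fixed-point-free antiholomorphic
involution of $M$. The foliation extends to a fibration of $M$ by
$\sigma$-invariant rational curves, tangent to the nullity, with normal bundle
$\cO(1)^{2n}$.
\end{prop}
\begin{proof}
Locally, the line field $\Delta|_U$ is given by quotients of analytic
functions. After cancelling common factors, it extends analytically to the
complement of a closed set $\Sigma$ which is locally contained in an analytic
set of codimension at least two. A limit of leaves is a totally geodesic
isometric immersion of $\C P^1$, tangent to the nullity, and so has normal
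bundle $\cO(1)^q$. We treat it as embedded in its normal disc bundle $M'$, to
which we pull back all structures.

The scalar $P$ in the last proof is, up to sign, the complex linear part of
$X\mapsto(\nabla_XT)^\perp$ on $\Delta^\perp$, for a section $T$ of $\Delta$.
Thus the position of $\sigma(p)$ on the leaf $\exp_p\Delta_p$ is an algebraic
function of $\Delta$ and $\nabla\Delta$ at $p$. It follows that $\sigma$ has a
subanalytic graph, and extends continuously to $M\setminus\Sigma$.

We claim that $\d\sigma$ is bounded on $U$. By the curve selection
lemma~\cite{BM}, it suffices to bound $\omega'$ along an analytic arc $p_t$,
$0\leq t<1$, lying in $U$ for $t>0$. The leaves $\ell_t$ through $p_t$ have a
limit $\ell_0\subset M'$. The bundle $\cL$ exists on $M'$, and so does a line
bundle $\cL'$, of degree one on $\ell_0$, with
\[
(\cL\otimes\cL')^{m+1}=K_M^{-1}\otimes K_M^{-1}.
\]
Over $U$, the volume forms $\omega^m$ and $\omega'^m$ give $\cL'$ a metric,
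whose curvature is $2\omega'$ by~\eqref{eq:fano}. So the cone of $\omega'$
defines, over $U$, a hermitian metric $h'$ on the bundle $V'=(J^1\cL')^*$. This
bundle is holomorphic on all of $M'$. It is trivial on $\ell_0$, being an
extension of $\cO^q$ by $J^1\cO(1)^*=\cO^2$.

Let $\nabla^0$ be the Chern connection of some smooth metric on $V'$, with
curvature $R^0$, and let $\nabla^0+\gamma$ be that of $h'$. For $t>0$ the
curvature of $h'$ annihilates $T\ell_t$. So $\gamma$, as a section of
$(T^*M\otimes\End V')|_{\ell_t}$, satisfies $\bar\partial\gamma=-R^0$. This
bundle has no holomorphic sections at $t=0$, so the elliptic estimate bounds
$\gamma$ uniformly for small $t$. By Gronwall's inequality, $h'$ and its
inverse are bounded along the arc. By~\eqref{eq:V}, so is $\omega'$. This
proves the claim.

Two points of $U$ can be joined by almost minimizing arcs which avoid $\Sigma$
and meet $M\setminus U$ finitely often. So $\sigma$ is Lipschitz, and its
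extension to $M$ is an antiholomorphic involution. On a limit $\ell_0$ of
leaves it induces a limit of fixed-point-free anti-M\"obius involutions with
bounded derivatives, and this is again fixed-point-free. By Kodaira's theorem,
the $\sigma$-invariant deformations of $\ell_0$ in $M'$ foliate a neighbourhood
of it analytically: an invariant section of $\cO(1)^q$ with one zero has two,
and so vanishes (see~\cite[\S3(F)]{HKLR}). This foliation agrees with $\Delta$
on an open set, so it is tangent to the nullity by analyticity. Thus
$\Delta|_U$ extends to all of $M$. Its leaves are spheres, so they form a
fibration.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pos}}

The form $\omega'$ is now K\"ahler on $M$, and~\eqref{eq:fano} holds
everywhere. So $M$ is Fano.

\smallbreak\emph{First case: $[\omega']=[\omega]$.} By
Lemma~\ref{lem:ward}(1), $\omega'=\omega$, so $\sigma$ is an isometry. Over a
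ball in the base of the fibration, it lifts to an antiholomorphic isometry
$\hat\sigma$ of the cone. This acts antilinearly on each $E_y$ and fixes no
line, so $\hat\sigma^2=-1$. As $\hat\sigma$ covers the identity of the base,
its derivative is a parallel antilinear isometry of $V$ with square $-\Id$.
Hence the cone is hyperk\"ahler, and the quaternionic span of $\cC$ is $E$.
By~\cite{Swann}, the base is then quaternion-K\"ahler with positive scalar
curvature, and $M$ is its twistor space with the canonical metric.

\smallbreak\emph{Second case: $[\omega']\neq[\omega]$.} Then $-\sigma^*$ is a
nontrivial involution of $H^2(M)$ preserving the K\"ahler cone, and
$b_2(M)\geq2$. Let $\Delta$ now denote the vertical line bundle, and put
$\nu=TM/\Delta$. The complexified tangent space of the base at a fibre $\ell$
is $H^0(\ell,\nu)$. Evaluation at $p\in\ell$ has kernel
$\nu_p\otimes\Delta_p^*$, and it is an isomorphism on real vectors, so this
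kernel is also $\bar\nu_p$. As $H^2(M,\Z)$ is torsion-free, we get
$c_1(\nu)=n\,c_1(\Delta)$ and
\[
c_1(M)=(n+1)\,c_1(\Delta).
\]
The index of $M$ is therefore $n+1$, since index $2n+2$ would force
$M=\C P^m$. Wi\'sniewski~\cite{Wis} proved that the Fano manifolds of dimension
$2n+1$ and index $n+1$ with $b_2\geq2$ are
\[
\F^{2n+1},\qquad \C P^n\times Q^{n+1},\qquad
P(\cO(2)\oplus\cO(1)^n)\to\C P^{n+1},
\]
where $Q^{n+1}$ is the quadric. The third, and the second for $n\geq2$, have
$b_2=2$ and two extremal contractions with images of different dimensions, so
$-\sigma^*$ would be trivial. In $\C P^1\times Q^2=(\C P^1)^3$, a curve of
anticanonical degree $4$ is constant in one factor, so its normal bundle is not
$\cO(1)^2$. Hence
\[
M=\F^{2n+1}=\{([z],[w]):z\in\C^{n+2},\ w\in(\C^{n+2})^*,\ w(z)=0\},
\]
and $\sigma$ exchanges the two projections.

Thus $\sigma(z,w)=(\phi^{-1}w,\phi z)$ for an antilinear isomorphism $\phi$.
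Since $\sigma$ preserves incidence, $\phi$ is a multiple of a hermitian form.
Since $\sigma$ has no fixed points, this form is definite. A fibre has
$c_1(\Delta)$-degree $2$ and is $\sigma$-invariant, so it has bidegree $(1,1)$.
There is only one such curve through $(z,w)$ and $\sigma(z,w)$: its projections
are the lines joining the projections of these points, and incidence determines
the correspondence between the two lines. So the fibres are the null curves of
the homogeneous metrics defined by $\phi$ in \S\ref{subsec:examples}. One of
these metrics lies in $[\omega]$, and it has $B=-1$ because $B$ is determined
by the area of a fibre. By Lemma~\ref{lem:ward}(1) it equals $g$. \qed

\section{Classification of metrics with hyperbolic leaves}\label{sec:neg}

\begin{thm}\label{thm:neg}
Let $M$ be a complete connected smooth K\"ahler manifold of finite volume and
real dimension $2m\geq4$. Then $M$ has nullity with $B>0$ if and only if its
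universal cover is holomorphically isometric, up to scale, to one of the
following\textup:
\begin{enumerate}
\item complex hyperbolic space $\C H^m$\textup;
\item the Siegel--Jacobi space $\J^m$\textup;
\item $\D^m$ with one of the metrics $g_{a,b}$, where $m$ is odd.
\end{enumerate}
\end{thm}

Again only necessity remains, and we take $B=1$ and $q>0$. Let $p\in U$, and
let $x\in E$ lie over $p$ with $h(x,x)=-1$. We identify $\Delta_p$ with
$x^\perp\subset E$ and $\Delta_p^\perp$ with $H$. For $T\in\Delta_p$, the
\emph{splitting tensor} is the real linear endomorphism $C_T$ of $H$ given by
\[
C_T\bigl(\theta(u)x\bigr)=\theta(u)T .
\]
It satisfies $C_{JT}=JC_T$.

\begin{lem}\label{lem:recurrence}
For every unit vector $T\in\Delta$, the map $C_T$ is an antilinear involution.
Moreover $k=1$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:complete}, the geodesic flow $\Phi_t$ of the leaves is
complete on the unit sphere bundle of $\Delta|_U$. The riemannian measure $\mu$
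of this bundle is finite. In $E$, the geodesic with velocity $T$ is
$x\cosh t+T\sinh t$. Write $C=C_T$. Since the flow preserves the Liouville
measure of each leaf, $\Phi_t^*\mu=v(t)\mu$ with
\[
v(t)=\det(\cosh t+C\sinh t)>0 .
\]
The integral of $v(t)$ is independent of $t$. By Fatou's lemma, at almost every
point $\liminf v(t)$ is finite both as $t\to\infty$ and as $t\to-\infty$. As
$v$ is a Laurent polynomial in $e^t$, it is constant. So $v=1$ and $\mu$ is
invariant.

In a parallel frame, the splitting tensor at time $t$ is
\[
C(t)=(\sinh t+C\cosh t)(\cosh t+C\sinh t)^{-1}.
\]
Because $v=1$, this is also a Laurent polynomial in $e^t$. By Poincar\'e
recurrence it is constant for almost every initial point, and hence for all.
Its derivative at $t=0$ is $\Id-C^2$, so $C^2=\Id$. Applied to $JT$, this gives
$(JC)^2=\Id$, so $C$ anticommutes with $J$.

If $T,T'$ were unit vectors in orthogonal complex lines, polarization would
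show that $C_{T'}$ anticommutes with both $C_T$ and $JC_T$. Then
$C_TC_{T'}=0$, which is impossible. So $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:neg}}]
Let $H_\R$ be the real form of $H$ fixed by $C_T$. The vectors
$e_1=(x+T)/\sqrt2$ and $e_2=(x-T)/(i\sqrt2)$ are a frame of $E$, and
$\theta(u)e_i\in H_\R$ for all real $u$. Choose a basis of $H_\R$ orthonormal
for $\operatorname{Re}h$. In these frames, the metrics of $E$ and $H$ have
matrices
\[
i\varepsilon=i\begin{bmatrix}0&1\\-1&0\end{bmatrix}\qquad\text{and}\qquad
\Id+i\beta ,
\]
with $\beta$ real and skew. The form $\theta=(a_1,a_2)$ consists of two columns
of real $1$-forms, which together are a coframe of $Y$. In particular $\theta$
maps $T^\C Y$ onto $\Hom(E,H)$.

\smallbreak\emph{The connection.} The connection matrix of $E$ is
$\gamma+i\alpha$, with $\gamma$ valued in $\mathfrak{sl}_2(\R)$ and $\alpha$ a
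real $1$-form. Write that of $H$ as $\eta+i\alpha+i\zeta$, with $\eta,\zeta$
real. The imaginary part of $\d^\nabla\theta=0$ is
$\zeta\wedge a_1=\zeta\wedge a_2=0$. By Cartan's lemma, the entries of $\zeta$
lie in the span of $a_1$ and in that of $a_2$, so $\zeta=0$. Unitarity now says
that $\eta$ is skew and $\d\beta=[\beta,\eta]$. We may thus choose the frames
so that $\beta$ is constant, and then $\eta$ commutes with $\beta$.

\smallbreak\emph{The curvature.} Introduce the $2$-form and the symmetric
matrix of $2$-forms
\[
\vartheta=a_1^\top\wedge a_2,\qquad
\Xi=a_1\wedge a_2^\top-a_2\wedge a_1^\top .
\]
They satisfy $\tr\Xi=2\vartheta$ and $(\vartheta+\Xi)\wedge\theta=0$. Put
$\kappa=\d\eta+\eta\wedge\eta$. Since
$\theta^*=i\varepsilon\,\theta^\top(\Id+i\beta)$,
equations~\eqref{eq:structure} become
\begin{gather}
\d\theta+\eta\wedge\theta+\theta\wedge\gamma=0,\qquad\d\alpha=-\vartheta,\qquad
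\d\gamma+\gamma\wedge\gamma=-\varepsilon\,\theta^\top\beta\wedge\theta,
\label{eq:MC}\\
\Omega=\kappa+\Xi\beta-i(\vartheta+\Xi).\notag
\end{gather}
The identity $\Omega\wedge\theta=0$ is now $(\kappa+\Xi\beta)\wedge\theta=0$.
One skew solution is
\begin{equation}\label{eq:kappa}
\kappa=-\vartheta\beta-\beta\,\Xi-\Xi\beta .
\end{equation}
It is the only one. Indeed, the difference $\kappa'$ of two solutions has
$\kappa'\wedge\theta=0$, so it vanishes on the kernel of every nonzero real
combination of $a_1,a_2$. As in \S\ref{subsec:cubic}, it is then given by a
symmetric trilinear map $W'$ on $H_\R$. The tensor $\langle W'(a,b,c),d\rangle$
is symmetric in $b,c$ and skew in $c,d$, hence zero.

Now $\kappa$ commutes with $\beta$, so~\eqref{eq:kappa} gives
$[\beta^2,\Xi]=0$. The values of $\Xi$ span the symmetric matrices. Therefore
\[
\beta^2=-s^2\,\Id,\qquad0\leq s<1,
\]
and $q$ is even if $s>0$. We also find
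$\Omega=-i(\Id-i\beta)(\vartheta+\Xi)$ and $\rho=(q+2)\vartheta$. Comparing
$\vartheta$ with the metric $\Id+i\beta$, the eigenvalues of $\rho$ on
$\Delta^\perp$ are a common nonzero multiple of $1/(1\pm s)$.

\smallbreak\emph{The models.} On the bundle of all frames chosen as above, the
components of $\theta,\gamma,\eta,\alpha$ form a coframe. By~\eqref{eq:MC}
and~\eqref{eq:kappa}, its structure functions are constants depending only on
$q$ and $s$, and so are the coefficients of $g$ and $\omega$ in this coframe.
Hence each component of $U$ is locally homogeneous, and is determined up to
local holomorphic isometry by $(q,s)$. In particular $\cN$ cannot drop rank at
the boundary of a component, so $U=M$. By completeness, $(q,s)$ determines the
universal cover.

It remains to see that the listed spaces realize every pair $(q,s)$. The
spaces $\J^m$ and $\D^m$ have nullity and finite volume quotients. They are not
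balls, as they contain entire curves. So the preceding analysis applies to
them. For $\J^m$, the isotropy group $O(m-1)$ is irreducible on
$\Delta^\perp$, so $s=0$. For $\D^m$, the form $\rho$ is a combination of the
two Fubini--Study forms which vanishes on $\Delta$, so its coefficients are
proportional to $(1,1,0)$. Its eigenvalues for $g_{a,b}$ then have ratio
$a/b=(1+s)/(1-s)$, and every $s\in(0,1)$ occurs.
\end{proof}

We draw three consequences. If $g$ is Einstein and has nullity, then
$\Ric=-2(m+1)Bg$. So Myers' theorem and the analyticity of Einstein metrics
give the first.

\begin{cor}\label{cor:KE}
A complete K\"ahler--Einstein manifold of positive scalar curvature has nullity
if and only if it is $\C P^m$ or the twistor space of a positive
quaternion-K\"ahler manifold, with its canonical metric up to scale.
\end{cor}

The spaces in Theorem~\ref{thm:neg} are noncompact, and Theorem~\ref{thm:zero}
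below deals with $B=0$. This gives the second.

\begin{cor}\label{cor:sc}
A closed real-analytic K\"ahler manifold with finite fundamental group has
nullity if and only if it is listed in Theorem~\textup{\ref{thm:pos}}.
\end{cor}

The third shows that the nontrivial examples cannot be reached through
hamiltonian $2$-forms.

\begin{cor}\label{cor:mobility}
The manifolds in Theorems~\textup{\ref{thm:pos}} and~\textup{\ref{thm:neg}}
which do not have CHSC have mobility one, as do their connected open subsets.
\end{cor}
\begin{proof}
By~\cite[Theorem 2]{CMR} and its proof, nullity with $B\neq0$ implies that
every hamiltonian $2$-form prolongs to a parallel hermitian endomorphism of
$V$. Over the dense set $U$, this is scalar by Lemma~\ref{lem:scalar}.
\end{proof}

\begin{rem}
For $B<0$ this argument uses only Lemma~\ref{lem:segre}. It therefore gives a
short proof of the known fact~\cite{CEMN,CMR,FKMR} that a smooth complete
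metric with nullity, $B<0$, and a nonparallel hamiltonian $2$-form is a
Fubini--Study metric.
\end{rem}

\appendix
\section{Flat leaves}

When $B=0$, the nullity comes from symmetries. For homogeneous riemannian
manifolds, Di Scala, Olmos and Vittone~\cite{DOV} related nullity to
\emph{transvections}, that is, Killing fields whose covariant derivative
vanishes at a given point. Here compactness and analyticity replace
homogeneity.

\begin{thm}\label{thm:zero}
Let $M$ be a closed connected real-analytic K\"ahler manifold with nullity and
$B=0$. Then $\pi_1(M)$ is infinite. The universal cover carries an abelian Lie
algebra $\mathfrak a$ of holomorphic Killing fields, normalized by all
isometries, such that at every point $p$ over $U$,
\[
\Delta_p=\{\xi_p:\xi\in\mathfrak a,\ (\nabla\xi)_p=0,\ (\nabla^2\xi)_p=0\}.
\]
\end{thm}
\begin{proof}
The leaves in $U$ are flat and complete~\cite{Maltz}. Let $T$ be a local
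section of $\Delta$, parallel along the leaves, and put
$\Phi_t(p)=\exp_p(tT)$. In a frame parallel along these geodesics,
$\d\Phi_t=\Id+t\nabla T$. The Fatou argument of Lemma~\ref{lem:recurrence}
shows that the polynomial $\det(\Id+t\nabla T)$ is $1$. So
$(\Id+t\nabla T)^{-1}$ is polynomial in $t$.

Since $R(T,\cdot)=0$, the pullback by $\Phi_t$ of the connection matrix of this
frame is independent of $t$. By induction on $j$, the components of $\nabla^jR$
at $\Phi_t(p)$ are therefore polynomials in $t$. They are bounded, hence
constant. So $\nabla_T\nabla^jR=0$ for all $j$. By Nomizu's
theorem~\cite{Nomizu} on Killing generators of simply connected analytic
manifolds, for each $p$ over $U$ and each $T\in\Delta_p$ the universal cover
has a Killing field $\xi_T$ with value $T$ and $\nabla\xi_T=0$ at $p$. It is
holomorphic, because the Lie derivative of $J$ along it is parallel and
vanishes at $p$. Let $\mathfrak a$ be the span of all these fields. The
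description of $\Delta_p$ follows from the identity $\nabla_X\nabla\xi=R(X,\xi)$
for Killing fields.

To see that $\mathfrak a$ is abelian, let $\xi=\xi_T$, and let $\eta$ be any
Killing field. Then $\chi=[\xi,\eta]$ has $\chi=\nabla_T\eta$ and
$\nabla\chi=0$ at $p$. Applying this to $\chi$ in place of $\eta$ gives
$[\xi,\chi]=0$. If $\eta$ is another generator of $\mathfrak a$, then likewise
$[\eta,\chi]=0$. At $p$ we then have
\[
|\chi|^2=g(\nabla_\xi\eta,\chi)=-g(\nabla_\chi\eta,\xi)
=-g(\nabla_\eta\chi,\xi)=0 ,
\]
so $\chi=0$.

Finally, $\xi_T$ and $\xi_{JT}$ are commuting symplectic vector fields, so
$\omega(\xi_T,\xi_{JT})$ is a constant, which is nonzero if $T\neq0$. Thus
$\xi_T$ has no zeros. On a closed simply connected manifold it would be
hamiltonian and would have one. Hence $\pi_1(M)$ is infinite.
\end{proof}

\end{document}
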